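\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}

\title[Volume convergence for Ricci flow]{Volume convergence and regularity for Ricci flow without noncollapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Ricci flow version of the Anderson--Cheeger volume conjecture: if the conjugate heat kernel of an $n$-dimensional flow is close to the Gaussian on $\RR^n$, then the entropy is almost zero and the curvature is small. No bound on entropy, volume or curvature is assumed. This follows from a linear estimate for the entropy in terms of the first $n$ eigenvalues of the drift Laplacian. Applications include a curvature bound in terms of Jacobians and a gap theorem for immortal flows on tori.
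\end{abstract}

\maketitle

\section{Introduction}

A point $x$ in a closed connected manifold $M^n$ with a Ricci flow $g(t)$, $t\in[-T,0]$, determines a probability measure at each negative time. With $\tau=-t$, this is the conjugate heat kernel based at $(x,0)$,
\begin{align}
 d\nu_t=(4\pi\tau)^{-\frac n2}\,\e^{-f}\,dv_{g(t)}\,.
\end{align}
On flat $\RR^n$ at $\tau=1$, it is the Gaussian $\gamma=(4\pi)^{-\frac n2}\e^{-|y|^2/4}$. The pointed Nash entropy
\begin{align}
 \cN(\tau)=\int f\,d\nu_{-\tau}-\frac n2\ \le\ 0
\end{align}
plays the role of the logarithm of a volume ratio. The flow is collapsed at scale $\sqrt\tau$ when $\cN(\tau)$ is very negative.

Anderson and Cheeger conjectured, and Colding proved in \cite{Co}, that a ball with almost nonnegative Ricci curvature has almost Euclidean volume if it is Gromov--Hausdorff close to a Euclidean ball of the same dimension. Noncollapsing is the conclusion of this theorem, not a hypothesis. It is the reason that collapse can be detected in a limit space; see \cite{ChC}.

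For Ricci flow, Bamler's compactness theory \cite{Ba2} produces limits without any noncollapsing assumption, with the slices $(M,d_t,\nu_t)$ converging as metric measure spaces. However, the regularity theory for these limits, \cite{Ba3,FL,LW}, starts from a lower bound for the entropy. The $\epsilon$-regularity theorems of \cite{HN,Ba1} and the pseudolocality theorems of \cite{P,W,HP} start from almost Euclidean entropy or isoperimetry. This leaves the question of whether a collapsing sequence of $n$-dimensional flows can converge to $\RR^n$, so that the collapse, and possibly high curvature, are invisible in the limit. To our knowledge this has been open. The first theorem shows that it cannot happen.

We say that the flow is \emph{$\delta$-Gaussian at time $-T$} if $(M,T^{-\frac12}d_{-T})$ and $\RR^n$ embed isometrically in a metric space so that the $1$-Wasserstein distance between $\nu_{-T}$ and $\gamma$ is at most $\delta$. This is the notion of distance between time slices used in \cite{Ba2}.

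\begin{Thm}\label{t:volume}
Given $\epsilon>0$, there exists $\delta=\delta(n,\epsilon)>0$ so that if the flow is $\delta$-Gaussian at time $-T$, then $\cN(T/2)\ge-\epsilon$ and
\begin{align}\label{e:reg}
 |\Rm|(\cdot,0)\le\frac{\epsilon}{T}\quad\text{on }B_0\bigl(x,\epsilon^{-1}\sqrt T\bigr)\,.
\end{align}
\end{Thm}

Only the low spectrum of the slice matters. Let $\cL=\Delta-\nabla_{\nabla f}$ be the drift Laplacian at time $-\tau$, and let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $-\tau\,\cL$. Hein and Naber \cite{HN} showed that $\lambda_1\ge\frac12$. On $\RR^n$, the first $n$ nonzero eigenvalues are equal to $\frac12$. Define the excess by
\begin{align}
 \cE_k(\tau)=\sum_{i=1}^k(2\,\lambda_i-1)\ \ge\ 0\,.
\end{align}

\begin{Thm}\label{t:entropy}
There exist $c,C>0$, depending only on $n$, so that if $\cE_n(T)\le c$, then
\begin{align}
 \cN(T/2)\ge-C\,\cE_n(T)\,.
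\end{align}
\end{Thm}

Flat tori show that $n$ cannot be replaced by $n-1$. With one direction fewer, the flow may collapse, but it must be almost Ricci flat. Here $S$ is the scalar curvature.

\begin{Thm}\label{t:ricci}
There exist $c,C>0$, depending only on $n\ge2$, so that if $\cE_{n-1}(T)\le c$ and $I=[-\frac{3T}4,-\frac T4]$, then
\begin{align}
 \sup_{t\in I}\Bigl|\int S\,d\nu_t\Bigr|+\int_I\int|\Ric|^2\,d\nu_t\,dt\le\frac CT\,\sqrt{\cE_{n-1}(T)}\,.
\end{align}
\end{Thm}

Theorem \ref{t:entropy} leads to a curvature bound with no smallness assumption. A closed one-form $\alpha$ will be called \emph{caloric} if $\partial_t\alpha=d\,\dv\alpha$. Locally, these are the differentials of solutions of the heat equation.

\begin{Thm}\label{t:jacobian}
There exists $p=p(n)$ so that if $\alpha_1,\dots,\alpha_n$ are caloric on $M\times[-T,0]$ with $|\alpha_i|\le1$ at time $-T$, and $J=|\alpha_1\wedge\dots\wedge\alpha_n|(x,0)$ is positive, then
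\begin{align}
 |\Rm|(x,0)\le\frac{1}{J^{p}\,T}\,.
\end{align}
\end{Thm}

Since Jacobians can be bounded from below by topology, this has consequences for long-time behavior:

\begin{Thm}\label{t:torus}
There exists $\beta=\beta(n)>0$ with the following property. Suppose that $M^n$ is closed and oriented, has a map of nonzero degree to the $n$-torus, and carries a Ricci flow $g(t)$ for $t\in[0,\infty)$. If
\begin{align}\label{e:growth}
 \liminf_{t\to\infty}\,t^{-\beta}\,\Vol(M,g(t))<\infty\,,
\end{align}
then $M$ is a torus and $g(t)$ converges exponentially to a flat metric.
\end{Thm}

In particular, an immortal flow on a torus either converges or has volume growing at least like a fixed power of $t$. No curvature or diameter bound is assumed; compare \cite{Lo}, where long-time limits are studied under both.

\vskip1mm
The starting point is an idea of Colding and Minicozzi \cite{CM}. They evolve eigenfunctions by the heat equation and use the results as test functions at later times. This gives a differential inequality for each $\lambda_k$, and the Hessian term in it gives a splitting when equality holds; see \cite{CZ} for the static case. We keep this term when equality only nearly holds, and find a time at which the eigenfunctions themselves have small Hessian. We then push $\nu$ forward to $\RR^n$ by the eigenfunctions. Integration by parts, as in Malliavin calculus \cite{Nu}, bounds the Fisher information of the image, and Gross's inequality \cite{G} bounds its entropy. Since the source and target have the same dimension, this bounds the entropy of $\nu$. Unlike in \cite{Co}, we never need to show that the map is almost onto.

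Bertrand and Fathi \cite{BF} showed that eigenfunctions with almost minimal eigenvalue on $RCD(1,\infty)$ spaces are almost Gaussian in the Wasserstein distance, which does not control volume. For eigenvalue pinching under positive Ricci curvature, see \cite{Pe}. Theorem \ref{t:ricci} is a parabolic relative of the loss of two dimensions under positive scalar curvature in \cite{WXZZ}. Changing basis from scale to scale, as we do for Theorem \ref{t:jacobian}, goes back to \cite{ChN}.

\section{Evolution of eigenvalue sums}

Until Section \ref{s:tori}, the constants $c,C>0$ depend only on $n$ and may change from line to line. Integrals with no measure indicated are taken against $\nu_t$. We will use four known facts about Ricci flows on closed manifolds.

\begin{enumerate}
\item[(A)] $\cN$ is nonincreasing in $\tau$ and $\tau\int(|\nabla f|^2+S)\le\frac n2$; see \cite{P,HN} and Section $5$ of \cite{Ba1}.
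\item[(B)] $S\ge-\frac{n}{2(t+T)}$, by the maximum principle.
\item[(C)] If $S\ge-\frac{4n}{\tau}$ on $M\times[-\tau,0]$, then $f\ge\cN(\tau)-C$ on $M$ at time $-\tau$; see Theorem $7.1$ in \cite{Ba1}.
\item[(D)] Given $\epsilon>0$, there exists $\delta=\delta(n,\epsilon)>0$ so that if $\cN(T/2)\ge-\delta$, then \eqref{e:reg} holds and $\Vol B_0(x,\sqrt T)\ge c\,T^{\frac n2}$; see Theorems $10.3$ and $6.1$ in \cite{Ba1}.
\end{enumerate}

Write $\Box=\partial_t-\Delta$. The next lemma is standard. Its first three identities are the unrescaled form of those in \cite{CM}.

\begin{Lem}\label{l:evolve}
If $\Box u=\Box v=0$, then $\int u$ is constant and
\begin{align}
 \partial_t\int u\,v&=-2\int\langle\nabla u,\nabla v\rangle\,,\\
 \partial_t\int\langle\nabla u,\nabla v\rangle&=-2\int\langle\Hess_u,\Hess_v\rangle\,.
\end{align}
Moreover, $\partial_t\int S=2\int|\Ric|^2$.
\end{Lem}

\begin{proof}
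The conjugate heat equation gives $\partial_t\int w=\int\Box w$ for every smooth $w$. We apply this to $u$, $uv$, $\langle\nabla u,\nabla v\rangle$ and $S$. For the third of these, the Ricci term in the Bochner formula cancels the derivative of the metric, leaving $\Box\langle\nabla u,\nabla v\rangle=-2\langle\Hess_u,\Hess_v\rangle$. For the last, $\Box S=2|\Ric|^2$.
\end{proof}

Given Lipschitz functions $v_1,\dots,v_k$ at time $-\tau$, let $Q$ be their covariance matrix with respect to $\nu_{-\tau}$ and set $D_{ij}=\int\langle\nabla v_i,\nabla v_j\rangle$. If $Q$ is invertible, then the min-max principle gives
\begin{align}\label{e:minmax}
 \cE_k(\tau)\le2\,\tau\,\Tr(Q^{-1}D)-k\,.
\end{align}

Fix $k\le n$. At each time, choose eigenfunctions $u_1,\dots,u_k$ for $\lambda_1,\dots,\lambda_k$ with $\int u_i\,u_j=2\,\tau\,\delta_{ij}$, and define the scale-invariant quantity
\begin{align}
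 \cH=\tau\sum_{i=1}^k\int|\Hess_{u_i}|^2\,.
\end{align}
The choice need not be continuous in time. The function $\cE_k$ is continuous, and a prime will denote the upper limit of forward difference quotients in $t$. As in \cite{CM}, a continuous function $h$ with $h'\le a$ on an interval grows there at rate at most $a$.

\begin{Lem}\label{l:sum}
At each time, $\tau\,\cE_k'\le\cE_k\,(1+\cE_k)-2\,\cH$.
\end{Lem}

\begin{proof}
Fix a time, solve the heat equation forward with initial values $u_1,\dots,u_k$, and form $Q$ and $D$ from the solutions. At the initial time, $Q_{ij}=2\tau\,\delta_{ij}$ and $D_{ij}=2\lambda_i\,\delta_{ij}$, so \eqref{e:minmax} is an equality there. It follows that $\cE_k'$ is at most the derivative of the right-hand side of \eqref{e:minmax}. Lemma \ref{l:evolve} gives $Q'=-2D$ and $\Tr D'=-2\cH/\tau$. Therefore
\begin{align}
 \tau\,\cE_k'&\le-2\tau\Tr(Q^{-1}D)+4\tau^2\Tr(Q^{-1}D\,Q^{-1}D)+2\tau^2\Tr(Q^{-1}D')\notag\\
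 &=\sum_{i=1}^k2\lambda_i\,(2\lambda_i-1)-2\,\cH\,.
\end{align}
The claim follows since $0\le2\lambda_i-1\le\cE_k$.
\end{proof}

Since $\cE_k$ cannot become negative, $\cH$ cannot stay large. This produces the times that we will work at.

\begin{Lem}\label{l:good}
Suppose that $T=1$ and $\cE_k(1)\le\delta$, where $0<\delta<\frac1{64}$. Then every interval of length $\frac18$ in $[-\frac78,-\frac18]$ contains a time at which
\begin{align}\label{e:good}
 \cE_k+\cH\le C\,\delta\quad\text{and}\quad\int\bigl(|\Ric|^2+|\nabla f|^2\bigr)\le C\,.
\end{align}
\end{Lem}

\begin{proof}
Lemma \ref{l:sum} shows that $\tau^2\cE_k$ is nonincreasing in $t$ as long as $\cE_k\le1$. Hence $\cE_k\le64\,\delta<1$ on $[-1,-\frac18]$. By (B), $S\ge-4n$ on $[-\frac78,0]$. Combining this with (A) gives
\begin{align}
 \Bigl|\int S\Bigr|\le4n\quad\text{and}\quad\int|\nabla f|^2\le8n\quad\text{on }\bigl[-\tfrac78,-\tfrac18\bigr]\,.
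\end{align}
On this interval, the continuous function $\Phi=\cE_k-\delta\int S$ satisfies $|\Phi|\le C_0\,\delta$ and, by Lemmas \ref{l:evolve} and \ref{l:sum},
\begin{align}
 \Phi'\le C_0\,\delta-2\Bigl(\cH+\delta\int|\Ric|^2\Bigr)
\end{align}
for some $C_0=C_0(n)$. If $\cH+\delta\int|\Ric|^2\ge9\,C_0\,\delta$ throughout an interval of length $\frac18$, then $\Phi$ drops by at least $\frac{17}8C_0\,\delta$ there. This contradicts $|\Phi|\le C_0\,\delta$.
\end{proof}

\section{Entropy lower bound}

We work next on a single time slice, rescaled so that $\tau=1$. Thus
\begin{align}
 \cL\,u_i=-\lambda_i\,u_i\,,\qquad\int u_i\,u_j=2\,\delta_{ij}\,,\qquad\lambda_1\ge\frac12\,.
\end{align}
Write $u=(u_1,\dots,u_k)$ and $|\Hess_u|^2=\sum_i|\Hess_{u_i}|^2$. We assume that
\begin{align}\label{e:small}
 \sum_{i=1}^k(2\lambda_i-1)+\int|\Hess_u|^2\le\delta\le1\,.
\end{align}
No curvature condition is used until the proof of Theorem \ref{t:entropy}.

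Let $G_{ij}=\langle\nabla u_i,\nabla u_j\rangle$ be the Gram matrix. We have no pointwise bound for $G$, so we first cut off the region where it is far from the identity $I_k$.

\begin{Lem}\label{l:cutoff}
There is a smooth $\eta:M\to[0,1]$ so that $|G-I_k|\le\frac12$ on the support of $\eta$ and
\begin{align}\label{e:cutoff}
 \int\Bigl((1-\eta^2)(1+|u|^2)+\eta^2\,|G-I_k|^2\,|u|^2+|\nabla\eta|^2\Bigr)\le C\,\delta\,.
\end{align}
\end{Lem}

\begin{proof}
For a unit vector $a\in\RR^k$, set $u_a=\sum a_i\,u_i$ and $h_a=|\nabla u_a|$. Then $1\le\int h_a^2\le1+\delta$ and $|\nabla h_a|\le|\Hess_u|$ almost everywhere. Since $\lambda_1\ge\frac12$, the variance of $h_a$ is at most $2\delta$. It follows that $\int h_a\ge1-2\delta$, and so $\int(h_a-1)^2\le5\delta$.

Let $a$ range over the standard basis vectors $e_i$ and the vectors $(e_i+e_j)/\sqrt2$ with $i<j$, and define $w\ge0$ by $w^2=\sum_a(h_a-1)^2$. Then $w$ is Lipschitz and
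\begin{align}\label{e:w}
 \int\bigl(w^2+|\nabla w|^2\bigr)\le C\,\delta\,.
\end{align}
On $\{w<1\}$, the function $w^2$ is smooth and polarization gives $|G-I_k|\le C_1\,w$ for some $C_1=C_1(n)\ge1$.

We also need \eqref{e:w} with the weight $|u|^2$. Set $\bar w=\min\{w,1\}$. Since $|\nabla u_i|\le1+w$, we have $\bar w\,|\nabla u_i|\le2w$ everywhere and $|\nabla u_i|\le2$ where $w\le1$. Multiplying the eigenvalue equation by $u_i\,\bar w^2$ and integrating by parts gives
\begin{align}
 \frac12\int u_i^2\,\bar w^2&\le\int\Bigl(\bar w^2\,|\nabla u_i|^2+2\,u_i\,\bar w\,\langle\nabla u_i,\nabla\bar w\rangle\Bigr)\notag\\
 &\le4\int w^2+\frac14\int u_i^2\,\bar w^2+16\int|\nabla w|^2\,.
\end{align}
Therefore
\begin{align}\label{e:hardy}
 \int|u|^2\,\bar w^2\le C\,\delta\,.
\end{align}

Finally, let $\eta=\theta(w)$, where $\theta$ is a fixed smooth function with values in $[0,1]$ that is one on $[0,\frac1{4C_1}]$ and zero on $[\frac1{2C_1},\infty)$. Then $1-\eta^2\le C\bar w^2$, $\eta\,|G-I_k|\le C\bar w$ and $|\nabla\eta|\le C|\nabla w|$. The lemma follows from \eqref{e:w} and \eqref{e:hardy}.
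\end{proof}

The next proposition is the main estimate. It is here that the number of eigenfunctions must equal the dimension.

\begin{Pro}\label{p:main}
If $k=n$, then $\int\eta^2\,f\ge\frac n2-C\,\delta$.
\end{Pro}

\begin{proof}
The map $u:M\to\RR^n$ is a local diffeomorphism near the compact support of $\eta$, with Jacobian $J=\sqrt{\det G}$. Hence the push-forward of $\eta^2\nu$ has the smooth compactly supported density
\begin{align}\label{e:rho}
 \rho(y)=\sum_{q\in u^{-1}(y)}\eta^2(q)\,m(q)\,,\qquad m=(4\pi)^{-\frac n2}\,\frac{\e^{-f}}{J}\,.
\end{align}
Here and below, such sums are over the finitely many preimages in the support of $\eta$.

We first bound the Fisher information of $\rho$ relative to $\gamma$. Let $G^{ij}$ be the inverse of $G$ and set $V_i=\sum_jG^{ij}\,\nabla u_j$. If $\psi$ is a smooth function on $\RR^n$, then $V_i(\psi\circ u)=(\partial_i\psi)\circ u$. With $\dv_fV=\dv V-\langle V,\nabla f\rangle$, we get
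\begin{align}
 \int_{\RR^n}\rho\,\partial_i\psi\,dy=\int\eta^2\,V_i(\psi\circ u)=-\int(\psi\circ u)\,\dv_f(\eta^2\,V_i)\,.
\end{align}
Since $\psi$ is arbitrary, this says that
\begin{align}\label{e:drho}
 \partial_i\rho+\frac{y_i}2\,\rho=\sum_{u^{-1}(y)}\eta\,\zeta_i\,m\,,\qquad
 \zeta_i=2\,V_i(\eta)+\eta\Bigl(\dv_fV_i+\frac{u_i}2\Bigr)\,.
\end{align}
The eigenvalue equation gives
\begin{align}
 \dv_fV_i+\frac{u_i}2=\sum_j\Bigl(\frac12\,\delta_{ij}-\lambda_j\,G^{ij}\Bigr)u_j+\sum_j\langle\nabla G^{ij},\nabla u_j\rangle\,.
\end{align}
Since $|G-I_n|\le\frac12$ on the support of $\eta$, it follows that
\begin{align}
 |\zeta|\le C\bigl(|\nabla\eta|+\eta\,|G-I_n|\,|u|+\delta\,|u|+|\Hess_u|\bigr)\,.
\end{align}
Thus $\int|\zeta|^2\le C\delta$ by \eqref{e:small}, \eqref{e:cutoff} and $\int|u|^2=2n$. Applying the Cauchy--Schwarz inequality to the sum in \eqref{e:drho}, and then the area formula, we obtain
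\begin{align}
 \int_{\{\rho>0\}}\Bigl|\nabla\log\frac\rho\gamma\Bigr|^2\rho\,dy\le\int_{\RR^n}\sum_{u^{-1}(y)}|\zeta|^2\,m\,dy=\int|\zeta|^2\le C\,\delta\,.
\end{align}

Let $a=\int\rho\,dy\le1$. The Gaussian logarithmic Sobolev inequality \cite{G} now gives
\begin{align}\label{e:lsi}
 \int_{\RR^n}\rho\,\log\frac\rho\gamma\,dy\le a\log a+\int_{\{\rho>0\}}\Bigl|\nabla\log\frac\rho\gamma\Bigr|^2\rho\,dy\le C\,\delta\,.
\end{align}

It remains to pull this back to $M$. Every term in \eqref{e:rho} is nonnegative, so $\rho\circ u\ge\eta^2\,m$ wherever $\eta>0$, however many preimages there are. The left-hand side of \eqref{e:lsi} is therefore
\begin{align}\label{e:pull}
 \int\eta^2\,\log\frac{\rho\circ u}{\gamma\circ u}\ge\int\eta^2\Bigl(\log\eta^2-f-\log J+\frac{|u|^2}4\Bigr)\,.
\end{align}
We estimate three of these terms with \eqref{e:cutoff}. First, $\eta^2\log\eta^2\ge\eta^2-1$, so $\int\eta^2\log\eta^2\ge-C\delta$. Second, $\frac14\int\eta^2|u|^2\ge\frac n2-C\delta$. Third, $2\log J\le\Tr G-n$ and $\Tr G\ge0$, so
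\begin{align}
 2\int\eta^2\log J\le\int(\Tr G-n)+n\int(1-\eta^2)\le C\,\delta\,,
\end{align}
where we used $\int\Tr G=\sum2\lambda_i$. Inserting these in \eqref{e:pull} and comparing with \eqref{e:lsi} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:entropy}]
Scale so that $T=1$, and take any $\delta>0$ with $\cE_n(1)\le\delta\le c$. Lemma \ref{l:good} gives $\tau\in[\frac12,\frac58]$ so that, after rescaling, the slice at time $-\tau$ satisfies \eqref{e:small} with $C\delta$ in place of $\delta$. Let $b=\int(1-\eta^2)$. If $c$ is small, then $b\le C\delta\le\frac12$.

By (B) and (C), we have $f\ge\cN(\tau)-C$ on this slice. Using this against $1-\eta^2$, and Proposition \ref{p:main} for the rest, gives
\begin{align}
 \cN(\tau)=\int\eta^2f-\frac n2+\int(1-\eta^2)\,f\ge-C\,\delta+b\,\bigl(\cN(\tau)-C\bigr)\,.
\end{align}
Thus $(1-b)\,\cN(\tau)\ge-C\delta$. By (A), $\cN(\frac12)\ge\cN(\tau)\ge-C\delta$. Now let $\delta$ decrease to $\cE_n(1)$.
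\end{proof}

\begin{proof}[Proof of Theorem \ref{t:volume}]
Scale so that $T=1$, and let $Z$ be the metric space containing both $M$ and $\RR^n$. Given $R\ge1$, truncate the coordinate function $y_i$ at $\pm R$ and extend it to a $1$-Lipschitz function $v_i:Z\to[-R,R]$. The products $v_i\,v_j$ are $2R$-Lipschitz. Hence the first and second moments of the $v_i$ with respect to $\nu_{-1}$ and $\gamma$ differ by at most $2R\,\delta$.

Given $\theta\in(0,1)$, choose $R$ large and then $\delta$ small, depending only on $n$ and $\theta$, so that the covariance matrix on $M$ satisfies $Q\ge2(1-\theta)\,I_n$. Since $\Tr D\le n$, \eqref{e:minmax} gives $\cE_n(1)\le n\,\theta/(1-\theta)$. For $\theta$ small, the theorem follows from Theorem \ref{t:entropy} and (D).
\end{proof}

\section{Ricci curvature}

When $k=n-1$, the gradients of the eigenfunctions still determine a frame, up to one sign. The scalar curvature can be computed from this frame.

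\begin{Lem}\label{l:scalar}
If $k=n-1$ and \eqref{e:small} holds, then
\begin{align}
 \Bigl|\int S\Bigr|\le C\,\sqrt\delta\,\Bigl(1+\int\bigl(S^2+|\nabla f|^2\bigr)\Bigr)^{\frac12}\,.
\end{align}
\end{Lem}

\begin{proof}
Near the support of $\eta$, define orthonormal vector fields $X_i=\sum_j(G^{-\frac12})_{ij}\nabla u_j$ for $i<n$. Let $X_n$ be a unit vector orthogonal to them, which is defined locally and up to sign. Since $\nabla_YX_n=-\sum_{i<n}\langle X_n,\nabla_YX_i\rangle X_i$ for every $Y$, we have $|\nabla X_i|\le C|\Hess_u|$ on the support of $\eta$ for all $i\le n$.

For any vector field $X$, commuting derivatives gives
\begin{align}
 \Ric(X,X)=\dv\bigl(\nabla_XX-(\dv X)\,X\bigr)+(\dv X)^2-\Tr(\nabla X\circ\nabla X)\,.
\end{align}
Each term is unchanged when $X$ is replaced by $-X$. Summing over the frame, we get a vector field $W$, well defined near the support of $\eta$, with
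\begin{align}
 |W|\le C\,|\Hess_u|\quad\text{and}\quad|S-\dv W|\le C\,|\Hess_u|^2
\end{align}
on that support. Integration by parts and \eqref{e:cutoff} give
\begin{align}
 \Bigl|\int\eta^2S\Bigr|\le\Bigl|\int\langle W,\eta^2\nabla f-2\eta\nabla\eta\rangle\Bigr|+C\delta\le C\sqrt\delta\Bigl(\int|\nabla f|^2\Bigr)^{\frac12}+C\delta\,.
\end{align}
By \eqref{e:cutoff} and the Cauchy--Schwarz inequality, $|\int(1-\eta^2)S|\le C\sqrt\delta\,(\int S^2)^{\frac12}$. Adding these proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ricci}]
Scale so that $T=1$, and take any $\delta>0$ with $\cE_{n-1}(1)\le\delta\le c$. Lemma \ref{l:good} gives times $t_1\in[-\frac78,-\frac34]$ and $t_2\in[-\frac14,-\frac18]$ at which \eqref{e:good} holds. Rescaling either slice to $\tau=1$ changes these bounds by a bounded factor. Since $S^2\le n|\Ric|^2$, Lemma \ref{l:scalar} gives $|\int S|\le C\sqrt\delta$ at both times. The theorem follows from $\partial_t\int S=2\int|\Ric|^2$ on $[t_1,t_2]$.
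\end{proof}

\subsection{Sharpness}
The number of eigenvalues cannot be reduced in Theorem \ref{t:entropy} or in Theorem \ref{t:ricci}. Consider the product of a Ricci flow on a closed $N^{n-k}$ with the flat torus $(\RR/L\ZZ)^k$. Testing \eqref{e:minmax} with cut-off coordinate functions shows that $\cE_k(1)\to0$ as $L\to\infty$, uniformly in $N$.

If $k=n-1$ and $N$ is a circle of length $\ell$, then Jensen's inequality gives $\cN(\frac12)\le\log\ell+C$, which tends to $-\infty$ as $\ell\to0$. If $k=n-2$ and $N$ is a shrinking round sphere, then $\int S$ is positive and independent of $L$.

\section{Jacobians and curvature}

If $\alpha$ is caloric, then $\Box|\alpha|^2=-2|\nabla\alpha|^2$, so $\max|\alpha|$ is nonincreasing. We will prove Theorem \ref{t:jacobian} in a stronger form that includes a volume bound on a cover.

\begin{Pro}\label{p:jacobian}
There exists $p=p(n)$ so that the following holds. Let $\alpha_i$ and $J$ be as in Theorem \ref{t:jacobian}. Let $\hat M\to M$ be a connected regular cover, with free abelian deck group $\Gamma$, on which the $\alpha_i$ are exact, and let $\hat x$ be a lift of $x$. Then there is an $r$ with $J^p\,T\le r^2\le T$ so that, at time zero,
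\begin{align}
 |\Rm|\le r^{-2}\ \text{ on }B_0(\hat x,2r)\quad\text{and}\quad\Vol B_0(\hat x,r)\ge c\,r^n\,.
\end{align}
\end{Pro}

Theorem \ref{t:jacobian} follows by taking the maximal free abelian cover.

\begin{proof}
Choose a primitive of $\alpha_i$ on $\hat M$ at time $-T$ and extend it by $\partial_tv_i=\dv\alpha_i$. Then $dv_i=\alpha_i$ and $\Box v_i=0$, and we may subtract a constant so that $v_i(\hat x,0)=0$. Let $\hat\nu_t$ be the conjugate heat kernel on $\hat M$ based at $(\hat x,0)$. The lifted flow has bounded geometry, so $\hat\nu_t$ has Gaussian decay; see \cite{CTY}. The $v_i$ grow at most linearly and have bounded derivatives. Hence Lemma \ref{l:evolve} applies to them.

Let $Q(\tau)$ and $D(\tau)$ be the matrices of the $v_i$ with respect to $\hat\nu_{-\tau}$. Lemma \ref{l:evolve} shows that $D$ is nondecreasing in $\tau$ as a quadratic form and that
\begin{align}\label{e:QD}
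 Q(\tau)=2\int_0^\tau D(s)\,ds\,.
\end{align}
We have $\det D(0)=J^2$. Since $\Tr D\le n$, we also have $\det D\le1$.

Fix $\sigma\in(0,\frac12)$, to be chosen depending only on $n$, and let $j\ge0$ be the first integer with
\begin{align}\label{e:pigeon}
 \det D(\sigma^jT)\le(1+\sigma)\det D(\sigma^{j+1}T)\,.
\end{align}
If \eqref{e:pigeon} fails for all integers below $j$, then $1\ge\det D(T)\ge(1+\sigma)^jJ^2$. Thus $j$ exists, and $\tau=\sigma^jT$ satisfies
\begin{align}
 \tau\ge J^p\,T\,,\qquad p=\frac{2\log(1/\sigma)}{\log(1+\sigma)}\,.
\end{align}
The eigenvalues of $D(\tau)$ relative to $D(\sigma\tau)$ are at least one and have product at most $1+\sigma$. Therefore $D(\tau)\le(1+\sigma)D(\sigma\tau)$. By \eqref{e:QD}, $Q(\tau)\ge2(1-\sigma)\,\tau\,D(\sigma\tau)$. We conclude that
\begin{align}\label{e:trace}
 2\,\tau\Tr\bigl(Q(\tau)^{-1}D(\tau)\bigr)-n\le n\,\frac{1+\sigma}{1-\sigma}-n\le4\,n\,\sigma\,.
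\end{align}

To apply Theorem \ref{t:entropy}, we pass to the closed manifolds $M_l=\hat M/l\,\Gamma$. Multiplying the $v_i(\cdot,-\tau)$ by a cutoff function on a large ball makes their supports lie in a compact set $\Omega$, while changing $Q$ and $D$ as little as we like. For large $l$, the set $\Omega$ embeds in $M_l$, so the functions descend. The conjugate heat kernel of $M_l$ is the push-forward of $\hat\nu_{-\tau}$. The $\hat\nu_{-\tau}$-measure of the union of the nontrivial $l\,\Gamma$-translates of $\Omega$ tends to zero as $l\to\infty$. Thus the matrices computed on $M_l$ converge to those computed on $\hat M$. By \eqref{e:minmax} and \eqref{e:trace}, we get $\cE_n(\tau)\le5\,n\,\sigma$ on $M_l$ for large $l$.

Choose $\sigma$ so small that Theorem \ref{t:entropy} and (D), with $\epsilon=\frac12$, apply to the flow on $M_l\times[-\tau,0]$. This gives both conclusions on $M_l$ with $r=\sqrt\tau$. They pass to $\hat M$, since a Riemannian covering maps each ball onto the corresponding ball.
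\end{proof}

A power of $J$ is needed. On a round sphere that will become extinct after a further time $s$, solutions of the heat equation given by first spherical harmonics have gradient proportional to $s^{\frac1{2(n-1)}}$. As $s\to0$, the curvature is then comparable to $J^{-\frac{2(n-1)}n}$ at a suitable point.

\section{Flows on tori}\label{s:tori}

In this section, $c$ and $C$ may also depend on the initial metric and on the map to the torus, but not on time. We will use two stability results for flat metrics.

\begin{enumerate}
\item[(E)] There exists $\theta_0(n)>0$ so that if a smooth metric on an $n$-torus is within $\theta_0$ in $C^0$ of a flat metric $\bar g$, then its Ricci--DeTurck flow with background $\bar g$ exists for all times $s>0$, stays uniformly equivalent to $\bar g$, and has $j$-th derivatives $O(s^{-j/2})$. This is the theorem of Koch and Lamm \cite{KL} on $\RR^n$, applied to periodic data. In particular, $\theta_0$ does not depend on the lattice.
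\item[(F)] Each flat metric on a torus has a neighborhood in the smooth topology from which the Ricci flow converges exponentially to a flat metric, \cite{GIK}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:torus}]
Let $p$ be as in Proposition \ref{p:jacobian} and set $\beta=\min\{\frac1{4p},\frac1{10}\}$. Pull back the coordinate one-forms of $\RR^n/\ZZ^n$ to $M$ and multiply them by a constant $\kappa>0$ so that they have length at most one at time zero. Let $\alpha_1,\dots,\alpha_n$ be the caloric forms with these initial values. They exist for all time, since $\alpha_i=\alpha_i(0)+dh_i$ where $\Box h_i=\dv\alpha_i(0)$. Their cohomology classes are fixed, so
\begin{align}\label{e:degree}
 |\alpha_i|\le1\quad\text{and}\quad\Bigl|\int_M\alpha_1\wedge\dots\wedge\alpha_n\Bigr|=c>0\quad\text{for all }t\,.
\end{align}
Let $\hat M$ be the cover given by the kernel of $\pi_1(M)\to\ZZ^n$. Its deck group is a subgroup of $\ZZ^n$. At each time, the primitives of the $\alpha_i$ form a $\sqrt n$-Lipschitz map $v:\hat M\to\RR^n$, and the deck transformation $z\in\ZZ^n$ translates $v$ by $\kappa z$. Consequently, a unit ball in $\hat M$ contains at most $C$ points of any orbit.

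By \eqref{e:growth}, there are arbitrarily large $t$ with $\Vol(M,g(t))\le C\,t^\beta$. Fix such a $t$.

\vskip1mm
\noindent\emph{Curvature and diameter.}
By \eqref{e:degree}, there is a point $x$ where $|\alpha_1\wedge\dots\wedge\alpha_n|\ge c\,t^{-\beta}$ at time $t$. Proposition \ref{p:jacobian}, applied on $[0,t]$, gives a scale $r$ with $r^2\ge c\,t^{1-p\beta}$. Thus $r\ge t^{\frac13}$ when $t$ is large. By that proposition and Bishop--Gromov comparison, every unit ball in $\hat M$ centered in $B_t(\hat x,\frac r2)$ has volume at least $c$. The bound on orbits then gives the same conclusion, with a smaller $c$, for unit balls in $M$ centered in $B_t(x,\frac r2)$.

If some point is at distance $d\le\frac r2$ from $x$, then at least $\frac d2$ disjoint unit balls are centered on a minimizing geodesic to it. Hence $d\le C\,t^\beta$. Since $C\,t^\beta<\frac r2$ for large $t$, and $M$ is connected, all of $M$ lies within distance $C\,t^\beta$ of $x$. We have shown that
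\begin{align}\label{e:flat}
 \operatorname{diam}(M,g(t))\le C\,t^\beta\quad\text{and}\quad\max_M|\Rm|(\cdot,t)\le t^{-\frac23}\,.
\end{align}

\vskip1mm
\noindent\emph{Closeness to a flat metric.}
Let $s=c_0\,t^{\frac23}$, where $c_0=c_0(n)$ is small. By \eqref{e:flat} and the doubling time estimate, on $[t,t+s]$ we have $|\Rm|\le2\,t^{-\frac23}$ and the metrics are within a factor of two of $g(t)$. The Hessian of a solution of the heat equation satisfies the Lichnerowicz heat equation along Ricci flow (see \cite{CLN} for both facts). Hence
\begin{align}
 \Box|\nabla\alpha_i|^2\le C(n)\,|\Rm|\,|\nabla\alpha_i|^2\,.
\end{align}
For $c_0$ small, it follows that $(t'-t)|\nabla\alpha_i|^2+|\alpha_i|^2$ is a subsolution of the heat equation for $t'\in[t,t+s]$. Thus $|\nabla\alpha_i|^2\le s^{-1}$ at time $t+s$.

Let $G_{ij}=\langle\alpha_i,\alpha_j\rangle$ at time $t+s$. The gradient and diameter bounds show that the oscillation of $G$ is at most $C\,t^{\beta-\frac13}$. The volume is still at most $C\,t^\beta$, so \eqref{e:degree} gives a point where $\det G\ge c\,t^{-2\beta}$. Let $\bar G$ be the value of $G$ there. Since $\Tr\bar G\le n$, we get $\bar G\ge c\,t^{-2\beta}\,I_n$. Therefore
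\begin{align}
 (1-\theta)\,\bar G\le G\le(1+\theta)\,\bar G\ \text{ on }M\,,\qquad\theta=C\,t^{3\beta-\frac13}\,.
\end{align}
As $\beta<\frac19$, we can make $\theta$ as small as we like by taking $t$ large.

In particular, the $\alpha_i$ form a closed coframe. The map $M\to\RR^n/\kappa\ZZ^n$ induced by $v$ is then a covering, so $M$ is a torus. Moreover,
\begin{align}
 g(t+s)=\sum_{i,j}G^{ij}\,\alpha_i\otimes\alpha_j
\end{align}
is within $C(n)\,\theta$ in $C^0$ of the flat metric $\bar g=\sum\bar G^{ij}\,\alpha_i\otimes\alpha_j$.

\vskip1mm
\noindent\emph{Convergence.}
By (E), the Ricci--DeTurck flow starting from $g(t+s)$ converges smoothly along a sequence of times to a $\bar g$-parallel metric, which is flat. The Ricci flow differs from this flow by diffeomorphisms. Thus some time slice of the Ricci flow is isometric to a metric in the neighborhood given by (F), and the theorem follows.
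\end{proof}

The product of a hyperbolic surface and a flat torus has a map of degree one to the $n$-torus, and its volume grows linearly along the flow. Thus $\beta$ must be less than one. We do not know the optimal values of $\beta$ and $p$.

\end{document}
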